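\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ppn}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hom}{Hom}

\title[Upper tails in random hypergraphs]{Upper Tails for Subgraph Counts and Eigenvalues of Random Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X_H$ count the copies of a fixed $r$-uniform hypergraph $H$, of maximum degree $\Delta\ge 2$, in the random $r$-uniform hypergraph $\cG^{(r)}_{n,p}$. We prove that for every $H$, every $\delta>0$, and $n^{-1/\Delta}\ll p\ll 1$,
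$$\P(X_H\ge(1+\delta)\E X_H)=\exp\left[-(1+o(1))\,\rho_H(\delta)\tbinom nr p^{\Delta}\log(1/p)\right],$$
where $\rho_H(\delta)$ is the value of an optimization problem over finite unions of ``mixed hubs'' that involves neither $n$ nor $p$. For $r\ge3$ such asymptotics were known only for special families of $H$. Liu and Zhao conjectured a general formula in which the hubs have compatible widths. We disprove their conjecture for every $r\geq 3$, and our formula shows that it is repaired by allowing arbitrary finite families of hubs. We also find the upper tail of the largest eigenvalue of $\cG^{(r)}_{n,p}$ in closed form.
\end{abstract}

\maketitle

\section{Introduction}

A sparse random graph that has too many copies of a fixed subgraph, or too large a top eigenvalue, usually owes the excess to a small planted structure. For the Erd\H os--R\'enyi graph $\cG_{n,p}$ this picture is now quite precise. The dense theory of Chatterjee and Varadhan \cite{CV} was carried into the sparse regime by Chatterjee and Dembo \cite{CD}, who reduced upper tails to an entropic variational problem, and the range of this reduction was widened in \cite{Eldan,Augeri,CoD}. The variational problem was solved for cliques by Lubetzky and Zhao \cite{LZ}, and for all subgraphs by Bhattacharya, Ganguly, Lubetzky and Zhao \cite{BGLZ}. For a connected subgraph of maximum degree $\Delta$ and $n^{-1/\Delta}\ll p\ll1$, the best strategy is to plant either a clique or a \emph{hub}, that is, a set of vertices joined to everything.\footnote{We write $f\ll g$ for $f=o(g)$. All limits are taken as $n\to\infty$.} The combinatorial method of Harel, Mousset and Samotij \cite{HMS} has since given the probabilities in this range and well below it \cite{BB,BK,CHMS}.

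The same two structures govern the largest eigenvalue. Bhattacharya and Ganguly \cite{BG}, using \cite{BGLZ,CoD}, showed that for $n^{-1/2}\ll p\ll1$,
\begin{equation}\label{eq:BG}
-\log\P\big(\lambda_1(\cG_{n,p})\ge(1+\delta)np\big)=(1+o(1))\min\left\{\tfrac12(1+\delta)^2,\ \delta(1+\delta)\right\}n^2p^2\log(1/p).
\end{equation}
Sparser graphs and other edge eigenvalues are treated in \cite{BBG,Basak,AB}.

Much less is known for the random $r$-uniform hypergraph ($r$-graph, for short) $\cG^{(r)}_{n,p}$, in which each $r$-subset of $[n]$ is an edge independently with probability $p$. Dudek, Polcyn and Ruci\'nski \cite{DPR} extended to hypergraphs the bounds of \cite{JOR}, which determine the exponent up to a logarithmic factor. Cook, Dembo and Pham \cite{CDP} reduced the upper tail to the entropic variational problem, in a range of $p$ that is in general narrower than $p\gg n^{-1/\Delta}$. That problem is harder than for graphs, because there is a continuum of structures between the clique and the hub. A \emph{mixed hub} with exponents $t_1+\dots+t_r=1$ and widths $c_1,\dots,c_r$ consists of the $r$-sets that can be ordered so that, for each $i$, the $i$-th vertex is among the first $c_i p^{\Delta t_i}n$ vertices. Liu and Zhao \cite{LiuZhao} conjectured that it is always optimal to plant a \emph{compatible} collection of mixed hubs, one in which the width is a function of the exponent. They proved this for cliques and for one further $3$-graph. Cook and Nguyen \cite{CN} confirmed it for complete $r$-partite $r$-graphs, tight cycles and the Fano plane.

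This paper determines the upper tail for every hypergraph in the whole range $n^{-1/\Delta}\ll p\ll1$. Mixed hubs turn out to be the right building blocks, but they cannot always be taken compatible. We also extend \eqref{eq:BG} to hypergraphs.

\subsection{Statement of Results}
Fix $r\ge2$ and an $r$-graph $H$ with maximum degree $\Delta\ge2$. Let $X_H$ be the number of injective maps $V(H)\to[n]$ that send every edge of $H$ to an edge of $\cG^{(r)}_{n,p}$. Our planting strategies are described by the following finite objects.

\begin{defn}\label{def:template}
A \emph{template} $\cT$ consists of a finite set $Q$ of \emph{classes}, each with an \emph{exponent} $\alpha_i\in[0,1]$ and a \emph{weight} $c_i>0$, together with a permutation-invariant set $\cE\subseteq Q^r$. We require that the weights of the classes of exponent $0$ add up to $1$, and that $\alpha_{i_1}+\dots+\alpha_{i_r}=1$ for all $(i_1,\dots,i_r)\in\cE$.

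A map $\varphi:V(H)\to Q$ is \emph{admissible} if
\begin{itemize}
\item every vertex of degree less than $\Delta$ is sent to a class of exponent $0$, and
\item every edge is sent either into $\cE$, or entirely to classes of exponent $0$.
\end{itemize}
Set
$$\Vol(\cT):=\sum_{(i_1,\dots,i_r)\in\cE}c_{i_1}\cdots c_{i_r},\qquad P_H(\cT):=\sum_{\varphi\text{ admissible}}\ \prod_{u\in V(H)}c_{\varphi(u)},$$
and, for $\delta>0$,
\begin{equation}\label{eq:rho}
\rho_H(\delta):=\inf\{\Vol(\cT):P_H(\cT)\ge1+\delta\}.
\end{equation}
The template is \emph{nested} if the classes of each exponent can be linearly ordered so that $\cE$ is closed under replacing an entry by an earlier class of the same exponent. It is \emph{compatible} if no two classes have the same exponent.
\end{defn}

To plant a template, give class $i$ about $c_ip^{\Delta\alpha_i}n$ vertices and insert all the edges prescribed by $\cE$. This uses about $\Vol(\cT)\binom nrp^\Delta$ edges and multiplies the expected number of copies of $H$ by at least $P_H(\cT)-o(1)$. Nested templates correspond to arbitrary finite unions of mixed hubs, and compatible templates to compatible collections. The function $\rho_H$ is finite, positive and continuous (Lemma \ref{lem:rho}).

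\begin{thm}\label{thm:main}
For every $r$-graph $H$ with maximum degree $\Delta\ge2$, every fixed $\delta>0$, and $n^{-1/\Delta}\ll p\ll1$,
\begin{equation}\label{eq:main}
\lim_{n\to\infty}\frac{-\log\P(X_H\ge(1+\delta)\E X_H)}{\binom nr p^{\Delta}\log(1/p)}=\rho_H(\delta).
\end{equation}
Moreover, the infimum in \eqref{eq:rho} is unchanged if it is restricted to nested templates.
\end{thm}

The proof is in Section \ref{sec:main} and has two main parts. The first solves the extremal problem of how few edges must be planted. We show that nearly all copies of $H$ in a planted hypergraph respect a single assignment of exponents to the entries of its edges. This rests on a pointwise version of the entropy proof of Shearer's inequality; for other stability results obtained from that proof, see \cite{EFKY}. The second part shows that planting is optimal. It uses the seeds and cores of \cite{HMS}. The new point is that every core lies in a small set determined by its rounded codegrees, which makes cores easy to count for all $H$ at once. The passage to nested templates adapts a shifting argument of Blekherman and Patel \cite{BP}.

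\begin{remark}
For $r=2$ the limit in \eqref{eq:main} is known (see \cite{BGLZ,BB,BK}). The lower bound on $p$ cannot be relaxed in general: when $p\ll n^{-1/\Delta}$ a hub would have less than one vertex, and the constant changes already for triangles \cite{LZ,HMS}.
\end{remark}

Let $\rho^\circ_H(\delta)\ge\rho_H(\delta)$ be the infimum in \eqref{eq:rho} over compatible templates. The constant conjectured by Liu and Zhao is obtained by optimizing over compatible collections whose exponents come from a finite list determined by $H$. In the present normalization it is therefore at least $\rho_H^\circ(\delta)$, and the next result disproves the conjecture.

\begin{thm}\label{thm:counter}
For every $r\ge3$ there is a connected $r$-graph $H$, with $19$ edges and maximum degree $3$, such that $\rho_H(\delta)\le0.95\,\rho^\circ_H(\delta)$ for all sufficiently large $\delta$.
\end{thm}

The better strategy is itself a planting, so the conjecture fails for the entropic variational problem as well as for the probability. The reason for the failure can be isolated. A \emph{labeling} of $H$ is a function $f:V(H)\to[0,1]$ that vanishes on vertices of degree less than $\Delta$ and has sum $0$ or $1$ on each edge. An edge $e$ with sum $1$ determines the vector $\sum_{u\in e:\,f(u)>0}\mathbf e_{f(u)}$ in the real vector space with basis $\{\mathbf e_t:0<t\le1\}$. Call the vectors arising in this way, from all labelings, the \emph{types} of $H$.

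\begin{ppn}\label{ppn:indep}
If the set of types of $H$ is linearly independent, then $\rho_H=\rho^\circ_H$.
\end{ppn}

For $r=2$ the only possible types are $\mathbf e_1$ and $\mathbf e_t+\mathbf e_{1-t}$ with $0<t\le\frac12$. These are independent, which explains why the phenomenon is not seen in graphs. Theorem \ref{thm:counter} and Proposition \ref{ppn:indep} are proved in Section \ref{sec:counter}.

We turn to eigenvalues. Let $A$ be the adjacency tensor of an $r$-graph $G$ on $[n]$, so that $A(i_1,\dots,i_r)$ is the indicator that $\{i_1,\dots,i_r\}$ is an edge. For $q>1$, the largest $q$-eigenvalue of $G$ is
$$\lambda^{(q)}(G):=\max\Big\{\sum_{i_1,\dots,i_r}A(i_1,\dots,i_r)\,u_{i_1}\cdots u_{i_r}\ :\ \sum_i|u_i|^q=1\Big\}.$$
The choice $q=r$ gives the usual spectral radius of a hypergraph, and $q=2$ gives the notion of Friedman and Wigderson \cite{FW}; see \cite{Nik}. Write $B_j(w):=\binom rjw^{r-j}(1-w)^j$.

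\begin{thm}\label{thm:ev}
Fix $r\ge2$, $q>1$ and $\delta>0$. For $n^{-(q-1)/q}\ll p\ll1$,
\begin{equation}\label{eq:ev}
\lim_{n\to\infty}\frac{-\log\P\big(\lambda^{(q)}(\cG^{(r)}_{n,p})\ge(1+\delta)n^{r-r/q}p\big)}{\binom nrp^{q/(q-1)}\log(1/p)}
=\min_{1\le j\le r}\ \inf_{0<w<1}\left(\frac{(1+\delta-w^{r/q})^q}{B_j(w)}\right)^{\frac1{q-1}}.
\end{equation}
When $q=r$, the right-hand side equals
\begin{equation}\label{eq:closed}
\min\left\{(1+\delta)^{\frac r{r-1}},\ \tfrac r{r-1}\,\delta\,(1+\delta)^{\frac1{r-1}}\right\}.
\end{equation}
\end{thm}

The case $q=r=2$ is \eqref{eq:BG}. The argument of \cite{BG} passes through cycle counts. Ours, given in Section \ref{sec:ev}, works with the test vector and leads to an anticoncentration bound for a sum of $r$ independent random variables.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Put $v:=|V(H)|$, $h:=|E(H)|$, $\eps:=p^\Delta$, $L:=\log(1/p)$, $X:=X_H$ and $G:=\cG^{(r)}_{n,p}$. Thus $n\eps\to\infty$ and $\E X=(1+o(1))n^vp^h$. We write $\mu$ for the uniform probability measure on any power of $[n]$.

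For an $r$-graph $I$ on $[n]$ with $|I|$ edges, let $U_I\subseteq[n]^r$ be the set of orderings of its edges, so that $\mu(U_I)=r!|I|/n^r$. Let $W_I$ be the function equal to $1$ on $U_I$ and to $p$ elsewhere. Then
$$\E_IX:=\E[X\mid I\subseteq G]=\sum_{\phi\text{ injective}}\ \prod_{e\in E(H)}W_I(\phi(e)).$$
Define $m_n(\delta):=\min\{|I|:\E_IX\ge(1+\delta)\E X\}$. We prove two statements. For every $\delta>0$,
\begin{equation}\label{eq:plant}
\lim_{n\to\infty}\frac{m_n(\delta)}{\binom nr\eps}=\rho_H(\delta),
\end{equation}
and for $0<\eta<\delta$,
\begin{equation}\label{eq:reduce}
(1-o(1))\,m_n(\delta-\eta)L\le-\log\P(X\ge(1+\delta)\E X)\le(1+o(1))\,m_n(\delta+\eta)L.
\end{equation}
Since $\rho_H$ is continuous, these imply \eqref{eq:main}. Nested templates are treated in Section \ref{sec:nested}.

For an admissible map $\varphi$, let $F(\varphi)$ be the set of edges that it sends into $\cE$. A vertex of positive exponent has degree $\Delta$ and all its edges lie in $F(\varphi)$, so
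\begin{equation}\label{eq:count}
\Delta\sum_{u\in V(H)}\alpha_{\varphi(u)}=|F(\varphi)|.
\end{equation}

\subsection{Proof of the Upper Bound in \eqref{eq:plant}}
By Lemma \ref{lem:rho}(b), there are templates $\cT$ with $P_H(\cT)>1+\delta$ and volume arbitrarily close to $\rho_H(\delta)$. Fix one. Choose disjoint sets $V_i\subseteq[n]$, $i\in Q$, with $|V_i|=(1+o(1))c_i\eps^{\alpha_i}n$. This is possible because $n\eps\to\infty$, the classes of positive exponent need only $o(n)$ vertices, and the other weights add up to $1$.

Let $I$ consist of the $r$-sets having an ordering in $V_{i_1}\times\dots\times V_{i_r}$ for some $(i_1,\dots,i_r)\in\cE$. Then $|I|\le(\Vol(\cT)+o(1))\binom nr\eps$. For an admissible $\varphi$, the injective maps with $\phi(u)\in V_{\varphi(u)}$ for all $u$ contribute
$$(1+o(1))\,p^{h-|F(\varphi)|}\prod_u c_{\varphi(u)}\eps^{\alpha_{\varphi(u)}}n=(1+o(1))\,n^vp^h\prod_uc_{\varphi(u)}$$
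to $\E_IX$, by \eqref{eq:count}. Hence $\E_IX\ge(P_H(\cT)-o(1))\E X$, and $m_n(\delta)\le|I|$ for large $n$.

\subsection{Proof of the Lower Bound in \eqref{eq:plant}}
Suppose that along a subsequence there are $r$-graphs $I=I_n$ such that $\E_IX\ge(1+\delta)\E X$ and $U:=U_I$ satisfies $\mu(U)\le\theta\eps$. We must show that $\rho_H(\delta)\le\theta$. For $F\subseteq E(H)$, let $\Hom_F$ be the set of maps $\phi:V(H)\to[n]$ with $\phi(e)\in U$ for all $e\in F$. Expanding the bound $W_I\le p+\mathbf 1_U$ gives
\begin{equation}\label{eq:expand}
1+\delta-o(1)\le\sum_{F\subseteq E(H)}\mu(\Hom_F)\,\eps^{-|F|/\Delta}.
\end{equation}
Fix $\zeta\in(0,\frac12)$. We will turn $U$ into a template of volume at most $\theta$ that captures this sum up to an error $O(\zeta^{1/\Delta})$. In this subsection, implied constants depend only on $H$ and $\theta$, unless stated otherwise.

Let $\nu$ be the uniform distribution on $U$, and put $N:=\log(1/\mu(U))$, which tends to infinity. For $0\le s\le r$ and $z\in[n]^s$, let
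$$g(z):=\frac{\mu(\{y\in[n]^{r-s}:(z,y)\in U\})}{\mu(U)},\qquad a(z):=\log g(z).$$
Thus $g$ is the density, with respect to $\mu$, of any $s$ coordinates of a sample from $\nu$, and it is symmetric in its arguments. For $x\in U$ and $S\subseteq[r]$ we write $a_S:=a(x_S)$. Then $a_\emptyset=0$ and $a_{[r]}=N$.

Given a threshold $K$ and sets $T\subseteq S$, say that $T$ \emph{splits} $x_S$ if
$$|a_S-a_T-a_{S\setminus T}|\le K.$$
This property depends only on $T$ and the subtuple $x_S$. With $\kappa(S):=N-a_S-a_{S^c}$, the set $S$ splits $x$ exactly when $|\kappa(S)|\le K$.

\begin{lem}\label{lem:good}
There are an integer $K\ge\log(1/\zeta)$ and a set $\cL$ of integers, each at least $-K$, with $K$ and $|\cL|$ bounded independently of $n$, such that the following hold for all $x\in U$ outside a set of $\nu$-measure $O(\zeta)$.
\begin{itemize}
\item[(G1)] For all $S,T\subseteq[r]$, we have $a_S\ge-K$ and $a_S+a_T\le a_{S\cup T}+a_{S\cap T}+K$.
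\item[(G2)] For all $T\subseteq S\subseteq[r]$, if $|a_S-a_T-a_{S\setminus T}|\le4\Delta K$, then $T$ splits $x_S$.
\item[(G3)] If $S$ splits $x$, then $\lfloor a_S\rfloor\in\cL$.
\end{itemize}
\end{lem}

\begin{proof}
Consider the candidates $K=(4\Delta)^i\lceil\log(1/\zeta)\rceil$ for $0\le i<\lceil1/\zeta\rceil$. The intervals $(K,4\Delta K]$ are disjoint, and there are $3^r$ pairs $T\subseteq S$. So for one of the candidates, (G2) fails with probability at most $3^r\zeta$. Fix this $K$.

Write $g_S=g(x_S)$. We have $\E_\nu[1/g_S]\le1$, and
$$\E_\nu\left[\frac{g_S\,g_T}{g_{S\cup T}\,g_{S\cap T}}\right]\le\int_{\{g_{S\cap T}>0\}}\frac{g_S\,g_T}{g_{S\cap T}}\dd\mu=1.$$
By Markov's inequality, (G1) fails with probability $O(e^{-K})=O(\zeta)$.

Let $w_s(k):=\nu(\lfloor a_S\rfloor=k)$, where $|S|=s$, and put $\omega:=\zeta e^{-K}/(2K+3)$. Let $\cL$ be the set of integers $k\ge-K$ such that $w_s(k)\ge\omega$ for some $s$. Then $|\cL|\le(r+1)/\omega$. At a point of $U$ that is split by $S$, the density of $\nu$ is $e^N\le e^Kg_Sg_{S^c}$. Under the density $g_Sg_{S^c}$ the two subtuples are independent. Moreover, $\lfloor a_{S^c}\rfloor$ leaves at most $2K+3$ possible values for $\lfloor a_S\rfloor$ when $S$ splits $x$. Therefore
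$$\nu\big(S\text{ splits }x,\ a_S\ge-K,\ \lfloor a_S\rfloor\notin\cL\big)\le e^K(2K+3)\,\omega=\zeta.\qedhere$$
\end{proof}

Call $x\in U$ \emph{good} if it satisfies (G1)--(G3). The set of good tuples is permutation-invariant.

\begin{lem}\label{lem:blocks}
Let $x$ be good. The sets that split $x$ form a Boolean algebra. If $S$ splits $x$ and $T\subseteq S$, then $T$ splits $x$ if and only if $T$ splits $x_S$.
\end{lem}

\begin{proof}
Clearly $\kappa(\emptyset)=0$ and $\kappa(S^c)=\kappa(S)$. By (G1), $\kappa\ge-K$ and
$$\kappa(S\cup T)+\kappa(S\cap T)\le\kappa(S)+\kappa(T)+2K.$$
If $S$ and $T$ split $x$, both terms on the left lie in $[-K,5K]$. By (G2), $S\cup T$ and $S\cap T$ split $x$.

Now let $S$ split $x$ and let $T\subseteq S$. Then
$$\kappa(T)-(a_S-a_T-a_{S\setminus T})=N+a_{S\setminus T}-a_S-a_{T^c}=\kappa(S)+a_{S^c}+a_{S\setminus T}-a_{T^c}.$$
The middle expression is at least $-K$, by (G1) for the pair $S,T^c$. The last is at most $2K$, by (G1) for the pair $S^c,S\setminus T$. The second claim now follows from (G2).
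\end{proof}

The atoms of this Boolean algebra will be called the \emph{blocks} of $x$. They partition $[r]$. Removing blocks one at a time and using Lemma \ref{lem:blocks}, we get
\begin{equation}\label{eq:blocksum}
\Big|N-\sum_{C\text{ a block of }x}\lfloor a_C\rfloor\Big|\le r(K+1),
\end{equation}
and each $\lfloor a_C\rfloor$ belongs to $\cL$ by (G3).

\medskip\noindent\textit{Construction of the template.}
Pass to a subsequence along which $K$ and $J:=|\cL|$ are constant, and write $\cL=\{k_1<\dots<k_J\}$. Consider the following finitely many linear forms in the vector $(k_1,\dots,k_J,N)$:
$$k_j,\qquad\text{and}\qquad k_{j_1}+\dots+k_{j_s}-N\quad(1\le s\le r,\text{ repetitions allowed}).$$
Along a further subsequence, each form either is bounded or tends to infinity in absolute value. Let $(k_1',\dots,k_J',N')$ be the orthogonal projection of the vector onto the common kernel of the bounded forms. The distance between the two vectors stays bounded as $n\to\infty$. Put $\ell(k_j):=k_j'/N'$. For large $n$ we have the following.
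\begin{itemize}
\item $\ell\ge0$ on $\cL$. Indeed, either $k_j$ is bounded and $k_j'=0$, or $k_j\to+\infty$ and $k_j'>0$.
\item $\ell(k)=0$ for every $k\in\cL$ with $k\le\Delta K$.
\item $\sum_C\ell(\lfloor a_C\rfloor)=1$ for every good $x$, because the form in \eqref{eq:blocksum} must be a bounded one.
\end{itemize}
For good $x$ and $i\in[r]$, let $C$ be the block containing $i$ and set
$$\beta_i(x):=\ell(\lfloor a_C\rfloor)/|C|.$$
These numbers are nonnegative, they add up to $1$, and they are permuted along with the entries of $x$. Let $\Gamma$ be the finite set of their values, together with $0$. Define the template $\cT_n$ as follows. Its classes are the pairs $(y,\beta)\in[n]\times\Gamma$, with exponent $\beta$ and weight $\eps^{-\beta}/n$, and
$$\cE:=\Big\{\big((x_1,\beta_1(x)),\dots,(x_r,\beta_r(x))\big):x\text{ is good}\Big\}.$$
Each element of $\cE$ has weight $\eps^{-1}n^{-r}$, so $\Vol(\cT_n)\le\mu(U)/\eps\le\theta$.

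It remains to show that for most $\phi\in\Hom_F$, the edges of $F$ through a vertex all assign it the same exponent. We identify each edge $e$ with $[r]$ in an arbitrary way.

\begin{lem}\label{lem:lift}
Let $F\subseteq E(H)$. For all $\phi\in\Hom_F$ outside a set of $\mu$-measure $O(\zeta^{1/\Delta})\eps^{|F|/\Delta}$, the tuples $\phi(e)$, $e\in F$, are good, and the following hold.
\begin{itemize}
\item[(a)] If $u\in e\in F$ and $\deg_Fu<\Delta$, then $\beta_u(\phi(e))=0$.
\item[(b)] If $e,e'\in F$ and $u\in e\cap e'$, then $\beta_u(\phi(e))=\beta_u(\phi(e'))$.
\end{itemize}
\end{lem}

\begin{proof}
By Finner's inequality (Lemma \ref{lem:finner}) and Lemma \ref{lem:good}, the maps for which some $\phi(e)$ is not good have measure $O(\zeta^{1/\Delta})\mu(U)^{|F|/\Delta}$.

Fix a linear order $\prec$ on $V(H)$. For $u\in e\in F$ put
$$b_{e,u}:=a\big(\phi|_{\{w\in e:\,w\preceq u\}}\big)-a\big(\phi|_{\{w\in e:\,w\prec u\}}\big),\qquad M_u:=\max\big(\{0\}\cup\{b_{e,u}:u\in e\in F\}\big).$$
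On $\Hom_F$ we have $\sum_{u\in e}b_{e,u}=N$ for each $e\in F$. The function $\exp(b_{e,u})$ is a conditional density: given the values of $\phi$ at the earlier vertices, its average over $\phi(u)$ is at most $1$. (We set it to $0$ when its denominator vanishes.) Since $\exp(M_u)\le1+\sum_{e\ni u}\exp(b_{e,u})$, integrating out the vertices in reverse order gives
$$\int_{\Hom_F}\exp\Big(\sum_uM_u\Big)\dd\mu\le(1+\Delta)^v.$$
By Markov's inequality, $\sum_uM_u\le|F|N/\Delta+K$ on $\Hom_F$, outside a set of measure $O(e^{-K})\mu(U)^{|F|/\Delta}$. Discard these sets for all $v!$ orders. For each remaining $\phi$ and every order,
\begin{equation}\label{eq:tight}
\sum_u\Big[(\Delta-\deg_Fu)M_u+\sum_{e\in F:\,e\ni u}(M_u-b_{e,u})\Big]=\Delta\sum_uM_u-|F|N\le\Delta K,
\end{equation}
and all the terms on the left are nonnegative.

To prove (a), note that \eqref{eq:tight} gives $b_{e,u}\le M_u\le\Delta K$ for every order. Placing $u$ first gives $a(\phi(u))\le\Delta K$. Placing $u$ last gives $N-a(\phi|_{e\setminus\{u\}})\le\Delta K$. By (G1), the tuple $\phi(e)$ then satisfies $-K\le\kappa(\{u\})\le(\Delta+1)K$. By (G2), $\{u\}$ is a block of $\phi(e)$. Its exponent is $\ell(\lfloor a(\phi(u))\rfloor)=0$.

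To prove (b), let $e\neq e'$ and $S:=e\cap e'$. Take an order that begins with $e\setminus S$ and continues with $S$. Then $\sum_{u\in S}b_{e,u}=N-a(\phi|_{e\setminus S})$ and $\sum_{u\in S}b_{e',u}=a(\phi|_S)$. So the tuple $\phi(e)$ satisfies
$$-K\le\kappa(S)=\sum_{u\in S}(b_{e,u}-b_{e',u})\le\sum_{u\in S}(M_u-b_{e',u})\le\Delta K.$$
By (G2), $S$ splits $\phi(e)$, and by symmetry it splits $\phi(e')$. By Lemma \ref{lem:blocks}, the blocks of either tuple that lie in $S$ are the minimal nonempty subsets of $S$ that split $\phi|_S$. Hence these blocks, and their exponents, are the same in both tuples.
\end{proof}

Take $\phi\in\Hom_F$ as in Lemma \ref{lem:lift}. Let $\beta_u$ be the common value of $\beta_u(\phi(e))$ over the edges $e\in F$ that contain $u$, with $\beta_u=0$ if there are none. Put $\varphi(u):=(\phi(u),\beta_u)$. This map sends the edges of $F$ into $\cE$. A vertex that has degree less than $\Delta$ in $H$, or lies in an edge outside $F$, has $\deg_Fu<\Delta$, so its exponent is $0$. Thus $\varphi$ is admissible and $F(\varphi)=F$. In particular, $\varphi$ determines the pair $(F,\phi)$. By \eqref{eq:count}, its weight is $n^{-v}\eps^{-|F|/\Delta}$. Summing over $F$ and $\phi$ and using \eqref{eq:expand}, we obtain
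$$P_H(\cT_n)\ge1+\delta-O(\zeta^{1/\Delta})-o(1).$$
Since $\zeta$ is arbitrary, $\rho_H(\delta')\le\theta$ for every $\delta'<\delta$. By continuity, $\rho_H(\delta)\le\theta$. This proves \eqref{eq:plant}.

\subsection{Proof of \eqref{eq:reduce}}
By \eqref{eq:plant}, $m_n(\delta')$ is of order $n^r\eps$ for each fixed $\delta'>0$. Constants in this subsection may depend on $H$, $\delta$ and $\eta$.

Let $I$ attain $m_n(\delta+\eta)$. Since $X\le n^v$,
$$\P(X\ge(1+\delta)\E X\mid I\subseteq G)\ge\eta\,\E X/n^v\ge c\,p^h.$$
Multiplying by $p^{|I|}$ gives the second inequality in \eqref{eq:reduce}.

For the first inequality put $m:=m_n(\delta-\eta)$ and $k:=\lceil C_1n^r\eps L\rceil$, where $C_1$ is a large constant. The next two paragraphs follow \cite{HMS}.

Call $I$ a \emph{seed} if $|I|\le hk$ and $\E_IX\ge(1+\delta-\eta/2)\E X$. Let $Z$ be the indicator that $G$ contains no seed. For a sequence of $k$ copies of $H$ in the complete $r$-graph, let $I_j$ be the union of the first $j$. Then $\E[X^kZ]$ is at most the sum of $p^{|I_k|}$ over the sequences for which no $I_j$ is a seed. The sum of $p^{|I_j|-|I_{j-1}|}$ over all choices of the $j$-th copy is $\E_{I_{j-1}}X$. Hence $\E[X^kZ]\le((1+\delta-\eta/2)\E X)^k$. If $C_1$ is large enough, Markov's inequality gives
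\begin{equation}\label{eq:noseed}
\P(X\ge(1+\delta)\E X,\ Z=1)\le p^m.
\end{equation}

Starting from a seed, repeatedly delete any edge whose deletion lowers $\E_IX$ by less than $\eta\E X/(2hk)$. This ends at a \emph{core}: an $r$-graph $I$ with $m\le|I|\le hk$ in which the deletion of any edge lowers $\E_IX$ by at least $\eta\E X/(2hk)$.

\begin{lem}\label{lem:container}
There is a family of $\exp(O(n^{r-1}\log L))$ $r$-graphs on $[n]$, each with $O(n^r\eps L^{h+1})$ edges, such that every core is contained in one of them.
\end{lem}

\begin{proof}
Let $I$ be a core. For $0\le s<r$ and $z\in[n]^s$, let $D(z)$ be the smallest integer power of $2$ that is at least $\int W_I(z,y)^\Delta\dd\mu(y)$. Then $\eps\le D\le1$, so there are only $\exp(O(n^{r-1}\log L))$ possibilities for the function $D$. Also, for each $s$,
\begin{equation}\label{eq:intD}
\int_{[n]^s}D\dd\mu\le2(\eps+\mu(U_I))=O(\eps L).
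\end{equation}

Let $x$ be an edge of $I$. Deleting it lowers $\E_IX$ by at most
$$\sum_{e\in E(H)}\ \sum_{\xi:\,e\to x\text{ bijective}}\ \sum_{\phi:\,\phi|_e=\xi}\ \prod_{e'\ne e}W_I(\phi(e')).$$
So for some $e$ and $\xi$, the average of the product over all maps $\phi$ extending $\xi$ is at least $c\,p^h/(\eps L)$. By Finner's inequality in the variables outside $e$, this average is at most $\prod_{e'\ne e}D(\xi|_{e\cap e'})^{1/\Delta}$. Taking $\Delta$-th powers and dividing by $\eps^{h-1}$ gives $\prod_{e'\ne e}(D(\xi|_{e\cap e'})/\eps)\ge c^\Delta\eps^{1-\Delta}L^{-\Delta}$. Since $\Delta/(\Delta-1)\le2$, it follows that
\begin{equation}\label{eq:R}
R_e(\xi):=\prod_{e'\ne e}\left(\frac{D(\xi|_{e\cap e'})}{\eps}\right)^{\frac1{\Delta-1}}\ge\frac{c'}{\eps L^2}.
\end{equation}
Each vertex of $e$ lies in at most $\Delta-1$ other edges. So Finner's inequality, now in the variables inside $e$ and with exponent $\Delta-1$, together with \eqref{eq:intD}, gives $\int_{[n]^e}R_e\dd\mu=O(L^{h-1})$. By Markov's inequality, only $O(n^r\eps L^{h+1})$ $r$-sets are the image of a map $\xi$ that satisfies \eqref{eq:R} for some $e$. These $r$-sets form an $r$-graph that contains $I$ and depends only on $D$.
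\end{proof}

If $G$ contains a seed, then it contains at least $m$ edges of one of the $r$-graphs in Lemma \ref{lem:container}. Using $\binom Mm\le(3M/m)^m$, this has probability at most
$$\exp\big(O(n^{r-1}\log L)\big)\big(CL^{h+1}p\big)^m=\exp\big(-(1-o(1))mL\big),$$
because $m\ge c\,n^r\eps\gg n^{r-1}$. Together with \eqref{eq:noseed}, this proves \eqref{eq:reduce}, and hence \eqref{eq:main}.

\subsection{Passing to Nested Templates}\label{sec:nested}
By Lemma \ref{lem:rho}(b), it is enough to show that for every template $\cT$ there are nested templates with volume at most $\Vol(\cT)+\eta$ and with $P_H\ge P_H(\cT)-\eta$, for arbitrarily small $\eta>0$. Implied constants here depend on $H$ and $\cT$.

Let $C_t$ be the total weight of exponent $t$ in $\cT$. For large $M$, consider the templates that have $M$ classes of weight $C_t/M$ for each exponent $t$ of $\cT$. Changing $\cE$ on $k$ tuples changes $\Vol$ and $P_H$ by $O(k/M^r)$. Call such a template \emph{simple} if each tuple of $\cE$ has distinct entries, and in that case regard $\cE$ as an $r$-graph on the classes. Let $P'=P_H-O(1/M)$ be the contribution of the injective admissible maps.

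Subdividing the classes of $\cT$ gives a simple template with volume at most $\Vol(\cT)$ and with $P'\ge P_H(\cT)-o(1)$ as $M\to\infty$. Among simple templates of volume at most $\Vol(\cT)$, choose one that maximizes
$$P'+\eta M^{1-2r}\sum_i\deg(i)^2.$$
The second term is $O(\eta)$, so the maximizer has $P'\ge P_H(\cT)-O(\eta)-o(1)$. Order the classes of each exponent by non-increasing degree.

Let $i$ precede $j$. Let $k$ be the number of edges that contain $j$ but not $i$, and that become non-edges when $j$ is replaced by $i$. Make all these $k$ replacements. The volume is unchanged, and $\sum\deg^2$ increases by at least $2k^2$. To compare the values of $P'$, pair each injective map that uses exactly one of $i,j$ with the map obtained by exchanging them. Among sets avoiding $i$ and $j$, the new link of $i$ is the union of the two old links, and the new link of $j$ is their intersection. So the number of admissible maps in each pair does not decrease. Maps using neither class are unaffected. A map using both can be lost only if it uses one of the $k$ edges, and such maps have total weight $O(kM^{-r-1})$. Maximality now gives $2\eta k^2M^{1-2r}=O(kM^{-r-1})$, so $k=O(M^{r-2}/\eta)$. Therefore, whenever $i$ precedes $j$,
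\begin{equation}\label{eq:almost}
\#\{y\in Q^{r-1}:(j,y)\in\cE,\ (i,y)\notin\cE\}=O(M^{r-2}/\eta).
\end{equation}

Fix an integer $s\ge1/\eta$, let $M$ be a multiple of $s$, and cut the list of classes of each exponent into $s$ equal intervals. A \emph{cell} is a product of $r$ intervals whose exponents add up to $1$. Let $d(b)$ be the density of $\cE$ in the cell $b$. Suppose that $b$ and $b'$ have the same exponents, and that $b$ is strictly earlier in every coordinate. Sample independent uniform points of $b'$ and $b$, and pass from the first to the second one coordinate at a time. By \eqref{eq:almost}, each step leaves $\cE$ with probability $o(1)$ as $M\to\infty$. Hence
\begin{equation}\label{eq:cells}
d(b')(1-d(b))=o(1).
\end{equation}

Let $\cD$ be the union of the cells that are, in every coordinate, no later than some cell of density at least $1/s$. Then $\cD$ defines a nested template, and $|\cE\setminus\cD|=O(M^r/s)$. If a cell of $\cD$ remains in $\cD$ when advanced by one interval in every coordinate, then it has density $1-o(1)$ by \eqref{eq:cells}. There is at most one other cell of $\cD$ on each diagonal, so there are $O(s^{r-1})$ of them in all. Thus $|\cD\setminus\cE|=(O(1/s)+o(1))M^r$. Replacing $\cE$ by $\cD$ therefore changes $\Vol$ and $P_H$ by $O(\eta)+o(1)$. Since $\eta$ is arbitrary, this completes the proof of Theorem \ref{thm:main}. \qed

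\section{Proof of Theorem \ref{thm:counter} and Proposition \ref{ppn:indep}}\label{sec:counter}

\subsection{Proof of Theorem \ref{thm:counter}}
First let $r=3$. The hypergraph $H$ has sixteen vertices
$$x_1,\dots,x_4,\qquad y_1,\dots,y_5,\qquad z_1,\dots,z_4,\qquad w_1,w_2,w_3,$$
each of degree $3$, and nine vertices of degree $1$. In the following list of its $19$ edges, each $*$ stands for a different vertex of degree $1$:
\begin{align*}
\mathsf A:&\quad z_1z_2*,\quad z_2z_3*,\quad z_2z_4*,\quad z_3z_4*,\quad z_3z_4*;\\
\mathsf B:&\quad y_1y_2y_5,\quad y_1y_3y_5,\quad y_2y_3y_5;\\
\mathsf C:&\quad y_1w_1*,\quad y_2w_2*,\quad y_3w_3*,\quad y_4w_3*;\\
\mathsf D:&\quad x_1x_2w_3,\quad x_1x_3w_1,\quad x_2x_4w_2,\quad x_3x_4w_1,\quad x_3x_4w_2;\\
\mathsf E:&\quad x_1y_4z_1,\quad x_2y_4z_1.
\end{align*}

There is exactly one labeling $f$ with sum $1$ on every edge. Indeed, the $\mathsf A$-edges force $f(z_i)=\frac12$ for all $i$. The $\mathsf B$-edges force $f(y_1)=f(y_2)=f(y_3)=:t$ and $f(y_5)=1-2t$. The $\mathsf C$-edges give $f(w_i)=1-t$ and $f(y_4)=t$, and the $\mathsf E$-edges give $f(x_1)=f(x_2)=\frac12-t$. The first $\mathsf D$-edge now forces $t=\frac13$, and the others determine $f(x_3)$ and $f(x_4)$. The result is
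$$f(x_i)=\tfrac16,\qquad f(y_i)=\tfrac13,\qquad f(z_i)=\tfrac12,\qquad f(w_i)=\tfrac23.$$

\medskip\noindent\textit{Compatible templates.}
In a compatible template, at most one admissible map has $F(\varphi)=E(H)$. Suppose that there is one, and let $c_1,c_2,c_3,c_4$ be the weights of the exponents $\frac16,\frac13,\frac12,\frac23$. The map has weight $c_1^4c_2^5c_3^4c_4^3$, and $\cE$ contains all orderings of the five patterns $\mathsf A,\dots,\mathsf E$. By the weighted AM--GM inequality,
\begin{equation}\label{eq:amgm}
\Vol\ge3c_3^2+c_2^3+6c_2c_4+3c_1^2c_4+6c_1c_2c_3\ge19\big(c_1^4c_2^5c_3^4c_4^3\big)^{3/19}.
\end{equation}
All other admissible maps have $|F(\varphi)|\le18$. By Lemma \ref{lem:rho}(a), every compatible template therefore satisfies
$$P_H\le(\Vol/19)^{19/3}+2^{19}\max\{1,\Vol\}^6.$$
Consequently $\rho_H^\circ(\delta)\ge(19-o(1))\,\delta^{3/19}$ as $\delta\to\infty$.

\medskip\noindent\textit{A better template.}
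Take one class of weight $1$ for each of the exponents $0,\frac16,\frac13,\frac23$, and two classes of weight $\frac12$ with exponent $\frac12$. Let $\cE$ contain all tuples with the exponent patterns $\mathsf A,\mathsf B,\mathsf C,\mathsf D$. Include a tuple with pattern $\mathsf E$ only if it uses the first of the two classes of exponent $\frac12$. The volume is $3+1+6+3+3=16$.

Both $\mathsf E$-edges pass through $z_1$. So a map with exponents $f$ is admissible as soon as it sends $z_1$ to the first class, and these maps have total weight $\frac12$. Rescaling with $s=(2\delta)^{3/19}$, as in Lemma \ref{lem:rho}(b), raises this weight to $\delta$. Hence
$$\rho_H(\delta)\le16\,(2\delta)^{3/19}<17.92\,\delta^{3/19}.$$
Since $17.92<0.95\cdot19$, the theorem follows for $r=3$.

For $r>3$, add $r-3$ new vertices of degree $1$ to each edge. The labeling $f$ is still unique, and the five terms in \eqref{eq:amgm} become
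$$\tbinom r2c_3^2+\tbinom r3c_2^3+2\tbinom r2c_2c_4+3\tbinom r3c_1^2c_4+6\tbinom r3c_1c_2c_3.$$
Substitute $(c_1,c_2,c_3,c_4)=\big((r-2)^{-1/2}c_1',\ c_2',\ (r-2)^{1/2}c_3',\ (r-2)c_4'\big)$. Each term becomes $\binom r3$ times the corresponding term of \eqref{eq:amgm} in the primed variables, and the monomial $c_1^4c_2^5c_3^4c_4^3$ acquires a factor $(r-2)^3$. Making the same change of weights in the better template, we see that both bounds are multiplied by $\binom r3(r-2)^{-9/19}$. \qed

\subsection{Proof of Proposition \ref{ppn:indep}}
Let $\cT$ be a template. The exponents of an admissible map form a labeling, so we may delete from $\cE$ every tuple whose exponents do not form a type of $H$. For each remaining pattern of exponents $\mathbf t=(t_1,\dots,t_r)$, let $V_{\mathbf t}>0$ be the total weight of the tuples of $\cE$ with that pattern. It is symmetric in $\mathbf t$. By linear independence, there are positive numbers $c(t)$, with $c(0)=1$, such that
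$$\log c(t_1)+\dots+\log c(t_r)=\log V_{\mathbf t}\qquad\text{for all these }\mathbf t.$$
The weights $c(t)$ and these patterns define a compatible template $\cT^\circ$, whose volume is $\sum_{\mathbf t}V_{\mathbf t}\le\Vol(\cT)$.

Fix a labeling $f$ that arises from an admissible map into $\cT$, and let $F$ be its set of edges with sum $1$. A vertex with $f(u)>0$ lies in exactly $\Delta$ edges of $F$, and the classes of exponent $0$ form a probability space. By Finner's inequality, the admissible maps with exponents $f$ have total weight at most
$$\prod_{e\in F}V_{f(e)}^{1/\Delta}=\prod_uc(f(u)).$$
This is the contribution of $f$ to $P_H(\cT^\circ)$. Hence $P_H(\cT^\circ)\ge P_H(\cT)$. \qed

\section{Proof of Theorem \ref{thm:ev}}\label{sec:ev}

In this section $\eps:=p^{q/(q-1)}$, so that $\eps^{1-1/q}=p$ and $n\eps\to\infty$. As before, $L=\log(1/p)$ and $\mu$ is the uniform probability measure. Write $u^{\otimes r}(x)=u(x_1)\cdots u(x_r)$. Then
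$$\bar\lambda:=\frac{\lambda^{(q)}(\cG^{(r)}_{n,p})}{n^{r-r/q}}=\max\Big\{\int A\,u^{\otimes r}\dd\mu\ :\ u\ge0,\ \int u^q\dd\mu=1\Big\}.$$
Denote the right-hand side of \eqref{eq:ev} by $\theta_*$, and put
$$\Lambda(\theta):=\max_{1\le j\le r}\ \max_{0\le w\le1}\left\{w^{r/q}+\theta^{1-1/q}B_j(w)^{1/q}\right\}.$$
If $\theta<\theta_*$, then $\Lambda(\theta)<1+\delta$ by compactness. If $\theta>\theta_*$, then the expression in braces exceeds $1+\delta$ for some $j$ and some $w\in(0,1)$.

\subsection{Proof of the Upper Bound in \eqref{eq:ev}}
Let $\theta>\theta_*$ and choose $j,w$ as above. Define $c$ by $\binom rjc^j=\theta$. Take a set $S$ of $\lceil c\,\eps^{1/j}n\rceil$ vertices, and plant all the $r$-sets that have exactly $j$ vertices in $S$. There are $(\theta+o(1))\binom nr\eps$ of them.

Let $u$ be constant on $S$ and on $S^c$, with $\int_{S^c}u^q\dd\mu=w$ and $\int_Su^q\dd\mu=1-w$. The planted edges contribute $(1+o(1))\,p\,\theta^{1-1/q}B_j(w)^{1/q}$ to $\int A\,u^{\otimes r}\dd\mu$. With probability $1-o(1)$, the edges inside $S^c$ contribute a further $(1+o(1))\,p\,w^{r/q}$. Therefore $\P(\bar\lambda\ge(1+\delta)p)\ge p^{(\theta+o(1))\binom nr\eps}$.

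\subsection{Proof of the Lower Bound in \eqref{eq:ev}}
We begin with a deterministic estimate.

\begin{lem}\label{lem:det}
Fix $\theta>0$. Uniformly over $u\ge0$ with $\int u^q\dd\mu=1$ and over $U\subseteq[n]^r$ with $\mu(U)\le\theta\eps$,
$$\Big(\int u\dd\mu\Big)^r+\frac1p\int_Uu^{\otimes r}\dd\mu\le\Lambda(\theta)+o(1).$$
\end{lem}

\begin{proof}
Let $Y,Y_1,\dots,Y_r$ be independent copies of $q\log u(x)$, where $x$ has density $u^q$. Fix $\zeta\in(0,\frac12)$. By the pigeonhole principle there is $K\ge\log(1/\zeta)$, bounded in terms of $\zeta$ and $r$, such that $\P(K<Y\le(2r+2)K)\le\zeta$. Also $\P(Y<-K)\le e^{-K}\le\zeta$.

Put $w:=\P(Y\le K)$. We apply H\"older's inequality where $u^q\le e^K$, and the bound $u\le u^qe^{-K(1-1/q)}$ elsewhere. This gives
$$\int u\dd\mu\le w^{1/q}+\zeta^{1-1/q}.$$

Next let $N:=\log(1/\eps)$, and split $U$ according to the size of $\eps(u^{\otimes r})^q$. The part where this is below $e^{-K}$ contributes at most $\theta pe^{-K/q}$ to $\int_Uu^{\otimes r}\dd\mu$. The part where it is above $e^K$ contributes at most $pe^{-K(1-1/q)}$. By H\"older's inequality, the rest contributes at most
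$$\theta^{1-1/q}\,p\ \P(|Y_1+\dots+Y_r-N|\le K)^{1/q}.$$

Call $Y_i$ \emph{small} if $|Y_i|\le K$, and \emph{large} if $Y_i>(2r+2)K$. Outside an event of probability $2r\zeta$, every $Y_i$ is small or large. If in addition $|\sum_iY_i-N|\le K$, then the sum of the large terms lies in the interval $J$ with center $N$ and length $(2r+2)K$. For large $n$ we have $0\notin J$.

If $Y$ is never large, the last probability is thus at most $2r\zeta$. Otherwise, let $S_1<S_2<\cdots$ be the partial sums of independent copies of $Y$ conditioned to be large. Their increments exceed the length of $J$, so $\sum_j\P(S_j\in J)\le1$. Hence
$$\P(|Y_1+\dots+Y_r-N|\le K)\le2r\zeta+\sum_{j=1}^rB_j(w)\,\P(S_j\in J)\le2r\zeta+\max_{1\le j\le r}B_j(w).$$
Combining these bounds and letting $\zeta\to0$ proves the lemma.
\end{proof}

Fix $0<\theta<\theta_*$, and choose $\eta\in(0,1)$ with $(1+2\eta)^r(\Lambda(\theta)+2\eta)<1+\delta$. As in \cite{CoD}, we take a union bound over a net of test vectors.

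Round each entry of a maximizer up to the nearest number of the form $\eta(1+\eta)^k$, $k\ge0$. This increases its $L^q(\mu)$ norm by at most $2\eta$. The original entries are at most $n^{1/q}$, so there are $\exp(O(n\log\log n))$ possible results. After normalizing, we obtain a deterministic set of that size such that, if $\bar\lambda\ge(1+\delta)p$, one of its members $u$ satisfies
\begin{equation}\label{eq:net}
\int A\,u^{\otimes r}\dd\mu>(\Lambda(\theta)+2\eta)\,p.
\end{equation}
Note that $n\log\log n\ll n^r\eps L$. Indeed, either $n\eps\ge\sqrt n$, or $L$ is of order $\log n$.

Fix $u$ in the net. Call an $r$-set \emph{light} if the value of $u^{\otimes r}$ on it is at most $\tau:=\eps^{-1/q}L^{-2}$, and \emph{heavy} otherwise. By Bernstein's inequality, the light edges contribute at most $p(\int u\dd\mu)^r+\eta p$ to \eqref{eq:net}, except with probability
$$\exp(-c\,\eta^2n^rp/\tau)=\exp(-c\,\eta^2n^r\eps L^2).$$
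By Markov's inequality, there are at most $n^r\tau^{-q}=n^r\eps L^{2q}$ heavy $r$-sets. The probability that more than $\theta\binom nr\eps$ of them are edges is therefore at most $\exp(-(\theta-o(1))\binom nr\eps L)$. If neither exception occurs, Lemma \ref{lem:det}, applied to the set $U$ of orderings of heavy edges, rules out \eqref{eq:net} for large $n$. A union bound over the net, followed by $\theta\uparrow\theta_*$, completes the proof of \eqref{eq:ev}.

\subsection{The Case $q=r$}
Differentiation shows that the infimum over $w$ of $(1+\delta-w)^r/B_j(w)$ occurs at
$$w=\frac{(r-j)(1+\delta)}{r\delta+r-j},$$
which is the endpoint $w=0$ when $j=r$. Its value is $\delta^{r-j}(1+\delta)^j/B_j(1-j/r)$.

Up to an additive constant, $\log B_j(1-j/r)=\gamma(j)+\gamma(r-j)$, where $\gamma(j)=j\log j-\log j!$ and $\gamma(0)=0$. The sequence $\gamma$ is convex, because its increments $j\log(1+1/j)$ increase. So the logarithm of the value is concave in $j$, and the minimum occurs at $j=r$ (a clique) or $j=1$ (a hub). These two cases give \eqref{eq:closed}. \qed

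\section{Discussions and Future directions}

Theorem \ref{thm:main} identifies the rate for every hypergraph, but \eqref{eq:rho} is an infimum over templates of unbounded size, and we do not have a closed form in general. Several questions remain.

\begin{itemize}
\item[(1)] Is the infimum in \eqref{eq:rho} always attained, with a number of classes bounded in terms of $H$? We have not determined $\rho_H$ exactly even for the hypergraph in Theorem \ref{thm:counter}.
\item[(2)] What happens for $p\ll n^{-1/\Delta}$? Classes with $np^{\Delta\alpha_i}\ll1$ are then unavailable. For graphs, the mean-field description itself eventually breaks down \cite{CHMS}.
\item[(3)] The proof of \eqref{eq:reduce} shows that on the upper tail event the hypergraph contains a core with high conditional probability. Describing the conditioned hypergraph more precisely would require a classification of the nearly optimal templates.
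\end{itemize}

\section{Appendix: Finner's Inequality and the Function $\rho_H$}

We use the following form of the generalized H\"older inequality.

\begin{lem}[Finner \cite{Finner}]\label{lem:finner}
Let $k\ge1$ be an integer, and let $(\Omega_u,\mu_u)$, $u\in V$, be finitely many finite measure spaces. Let $S_1,\dots,S_m\subseteq V$. Suppose that each $u$ lies in at most $k$ of these sets, and in exactly $k$ unless $\mu_u$ is a probability measure. If $f_i\ge0$ is a function of the coordinates in $S_i$, then
$$\int\prod_{i=1}^mf_i\ \prod_{u\in V}\mathrm d\mu_u\le\prod_{i=1}^m\Big(\int f_i^k\prod_{u\in S_i}\mathrm d\mu_u\Big)^{1/k}.$$
\end{lem}

\begin{lem}\label{lem:rho}
Let $\cT$ be a template.
\begin{itemize}
\item[(a)] The admissible maps with $F(\varphi)=F$ have total weight at most $\Vol(\cT)^{|F|/\Delta}$, and exactly $1$ if $F=\emptyset$.
\item[(b)] For $s>0$, let $\cT^s$ be the template with weights $c_is^{\alpha_i}$. Then $\Vol(\cT^s)=s\Vol(\cT)$, and the weight of each admissible $\varphi$ is multiplied by $s^{|F(\varphi)|/\Delta}$. If $s\ge1$, then $P_H(\cT^s)-1\ge s(P_H(\cT)-1)$.
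\item[(c)] The function $\rho_H$ is positive, finite, non-decreasing and continuous on $(0,\infty)$.
\end{itemize}
\end{lem}

\begin{proof}
For (a), a vertex with $\deg_Fu<\Delta$ must be sent to a class of exponent $0$, and these classes form a probability space. Apply Lemma \ref{lem:finner} with $k=\Delta$ to the indicator of $\cE$, once for each edge of $F$. If $F=\emptyset$, the maps in question are all the maps into the classes of exponent $0$.

Part (b) follows from \eqref{eq:count}. For the last claim, note that a nonempty $F(\varphi)$ contains all $\Delta$ edges through a vertex of positive exponent.

For (c), part (a) gives $P_H\le(1+\Vol^{1/\Delta})^{|E(H)|}$, so $\rho_H>0$. Consider the template with a class of exponent $0$, a class of exponent $1$ and weight $\delta$, and all tuples that use the second class exactly once. It has $P_H\ge1+\delta$, so $\rho_H$ is finite. Finally, (b) gives $\rho_H(\delta)\le\rho_H(s\delta)\le s\rho_H(\delta)$ for $s\ge1$, which implies continuity.
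\end{proof}

\end{document}
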